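\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PC}{\overline{\mathcal{O}}}
\newcommand{\dist}[2]{\langle #1,#2\rangle}

\title[Unique ergodicity and rotations for wild attractors]{Unique ergodicity and irrational rotation dynamics for wild attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Our main result (Theorem 1.1) is that every wild attractor of a $C^3$ unimodal map with a non-flat critical point and repelling periodic points is uniquely ergodic. Hence such a map has a physical measure. This measure is never mixing. We also prove that, for any fixed large critical order $\ell$, every irrational circle rotation is a factor of a wild attractor in the family $|x|^\ell+c$ (Theorem 1.2). A variant of the construction shows that a uniform bound on the number of children of symmetric nice intervals does not force a wild attractor at any critical order (Theorem 1.3).
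\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An interval map $f$ is \emph{unimodal} if it has exactly one turning point. We put this point at $0$, write $x_n=f^n(0)$, and denote the critical orbit by $\mathcal O=\{x_n\}_{n\ge0}$. Let $\mathcal A$ be the class of unimodal maps such that
\begin{itemize}
\item $f$ is $C^3$ and $f'\neq0$ away from $0$;
\item up to local $C^3$ changes of coordinates in the source and the target, $f$ equals $|x|^\ell$ near $0$, for some real $\ell>1$ called the \emph{critical order};
\item all periodic points are hyperbolic repelling.
\end{itemize}
A map $f\in\mathcal A$ has a \emph{wild attractor} if it is not infinitely renormalizable, $\omega(0)$ is a Cantor set, and the \emph{basin} $\{x:\omega(x)\subset\omega(0)\}$ has positive Lebesgue measure. In this case $\omega(0)=\PC$ is a minimal set, and for negative Schwarzian derivative its basin has full measure \cite{BL}.

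Lyubich and Milnor \cite{LM} found that a Fibonacci map acts on $\PC$ as an extension of the golden rotation. Bogdanov and Bufetov \cite{BB} obtained every irrational angle in $(3/5,2/3)$ in a similar way. They showed that for a quadratic critical point $\PC$ has Hausdorff dimension $0$ under arithmetic conditions on the angle. For $\ell\le2$ these sets do not attract typical orbits \cite{L,Sh}. For large $\ell$ the Fibonacci set does, by the theorem of Bruin, Keller, Nowicki and van Strien \cite{BKNS}; see also \cite{DG}. Bruin \cite{B1} extended this to a class of Fibonacci-like maps. The known wild attractors include extensions of certain rotations and weakly mixing systems \cite{BKP}, as well as adding machines \cite{LS,AC}.

This leads to the question of which dynamics a wild attractor can carry, and first of all whether the orbits it attracts have time averages. In general it is known that the entropy is zero \cite{BL} and that the complexity is $O(n\log n)$ (Li and Shen \cite{LS}). Neither property implies unique ergodicity. Minimal post-critical sets of zero entropy can carry several, or even uncountably many, ergodic measures \cite{B2,CR}. For Lorenz maps there are Cantor attractors with two ergodic measures and no physical measure \cite{MW}. We show that this cannot happen for unimodal maps.

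\begin{thm}[Unique ergodicity]\label{thm:ue}
Let $f\in\mathcal A$ have a wild attractor.
\begin{enumerate}
\item There is exactly one $f$-invariant probability measure $\mu$ on $\PC$. Consequently, $\frac1n\sum_{i<n}\delta_{f^i(x)}\to\mu$ for every $x$ in the basin, and $\mu$ is a physical measure.
\item The measure $\mu$ is not mixing.
\end{enumerate}
\end{thm}

Nothing is assumed about the combinatorics or the critical order. The attractor of an infinitely renormalizable map is an adding machine, so all Cantor attractors in $\mathcal A$ are uniquely ergodic. In particular, the non-uniquely ergodic examples of \cite{B2,CR} are not attractors at any critical order.

In the other direction, there is no arithmetic restriction on the rotations which occur.

\begin{thm}[Rotations as factors of wild attractors]\label{thm:rot}
There is $\ell_0$ with the following property. For every real $\ell\ge\ell_0$ and every irrational $\theta$ there is $c$ such that $f(x)=|x|^\ell+c$ is non-renormalizable, has a wild attractor, and $f|_{\PC}$ is semiconjugate to the circle rotation by $\theta$.
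\end{thm}

Thus polynomials of a single even degree realize all angles, including the Liouville ones. The maps we use may have arbitrarily long saddle-node cascades. Such cascades are excluded by the hypotheses of \cite{B1}; Li and Shen \cite[\S2.2]{LS} suggested that they should not be an obstruction. They also asked whether a uniform bound on the number of children of nice intervals (see Section~\ref{sec:ue}) implies a wild attractor for large $\ell$. For symmetric nice intervals, which are the ones counted in their main results, the answer is negative.

\begin{thm}[Few children and no attractor]\label{thm:children}
There are $N$ and a non-renormalizable kneading sequence such that for every $\ell>1$ a map $|x|^\ell+c$ with this kneading sequence has no wild attractor, although each of its symmetric nice intervals has at most $N$ children.
\end{thm}

\begin{remark}
The maps in Theorem~\ref{thm:rot} are not the $\theta$-recurrent maps of \cite{BB}, and we do not claim that our semiconjugacy is almost one-to-one. We do not estimate $\ell_0$. Theorem~\ref{thm:children} says nothing about children of non-symmetric intervals.
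\end{remark}

Theorem~\ref{thm:ue} is proved in Section~\ref{sec:ue}. A wild attractor forces bounded geometry over several consecutive generations of children, at infinitely many scales. This is a version of the principle that decay of geometry excludes wild attractors \cite{L,LS}. The new step is to compare return times at such a scale, uniformly in the lengths of central cascades. It gives one tower which has definite mass for all invariant measures. We then conclude in the spirit of Boshernitzan \cite{Bo} and Katok \cite{K}.

In Section~\ref{sec:comb} we define a family of kneading maps and fit it to a given angle. Section~\ref{sec:bounds} gives a priori bounds which depend neither on $\ell$ nor on the lengths of the cascades. In Section~\ref{sec:drift} we deduce Theorem~\ref{thm:rot}. Two ideas in these sections come from \cite{BKNS,B1}: to bound a scaling factor by a power of its own logarithm, and to treat the induced map as a random walk. Section~\ref{sec:middle} proves Theorem~\ref{thm:children}. The results we quote are stated in the Appendix.

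\section{Unique ergodicity}\label{sec:ue}

In this section $f\in\mathcal A$ has a wild attractor. After a $C^3$ change of coordinate, $f$ is even near $0$.

An open interval $I$ is \emph{nice} if the forward orbit of $\partial I$ avoids $I$. Its \emph{entry domains} are the components of the set of points which visit $I$ at a positive time. The first entry time is constant on each of them. Entry domains inside $I$ are \emph{return domains}. The \emph{landing domains} are the other entry domains and $I$ itself, the latter with time $0$. If $0\in I$, then all landing domains, and all return domains not containing $0$, are mapped diffeomorphically onto $I$.

An interval $J$ is \emph{$\tau$-well inside} $I$ if both components of $I\setminus J$ have length at least $\tau|J|$. A nice interval is \emph{$\tau$-nice} if all its return domains are $\tau$-well inside it. A \emph{child} of a nice interval $I\ni0$ is a component $J\ni 0$ of $f^{-t}(I)$, $t\ge1$, such that $f^{t-1}$ maps a neighbourhood of $f(J)$ diffeomorphically onto $I$. We call $t$ its \emph{transition time}.

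By a \emph{critical interval} we mean a small nice interval, symmetric about $0$, without periodic endpoints. There are arbitrarily small ones. The children of a critical interval $I$ are critical intervals, and a larger transition time gives a strictly smaller child. We use the following notation:
\begin{itemize}
\item $\nu(I)$ is the number of children, which is finite by Lemma~\ref{lmm:quoted};
\item $\Gamma I$ is the smallest child, and $t(I)$ is its transition time;
\item $s(I)$ is the first return time of $0$ to $I$;
\item $R(I)$ is the maximum over $\PC$ of the first positive entry time to $I$;
\item $I^0=I$, and $I^{j+1}$ is the return domain of $I^j$ containing $0$;
\item $I^*=I^N$, where $N\ge1$ is the least integer with $x_{s(I)}\notin I^N$.
\end{itemize}
The number $N$ is finite because $I$ is small and $f$ is not infinitely renormalizable. The next lemma is combinatorial, and its estimates do not involve $N$.

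\begin{lmm}[Children and entry times]\label{lmm:times}
Let $I$ be a critical interval with $\nu(I)\le K$.
\begin{enumerate}
\item $\Gamma I\subset I^*$, and $\Gamma I'\subset\Gamma I$ for every critical interval $I'\subset I$.
\item At most $K$ return domains of $I$ meet $\PC$, and $R(I)\le t(I)\le s(\Gamma I)$.
\item Every point of $\PC\cap I$ lands in $I^1$ after at most $K-1$ returns to $I$. Moreover,
$$R(I^1)\le K R(I),\qquad R(I^*)\le K\bigl(R(I)+s(I^*)\bigr).$$
\end{enumerate}
\end{lmm}

\begin{proof}
We use two constructions.

First, let $f^n:D\to I$, $n\ge0$, be a diffeomorphism, where $D$ meets $\PC$. Let $e(D)\geq1$ be the first entry time of $0$ to the nice interval $D$. The entry domains of $D$ containing $x_0,\dots,x_{e(D)-1}$ have different entry times, so only the first one contains $0$. Hence $I$ has a child with transition time $e(D)+n$.

Second, let $s=s(I)$ and $y\in\PC\cap(I^j\setminus I^{j+1})$ with $0\le j<N$. The map $f^{js}$ sends each component of $I^j\setminus I^{j+1}$ diffeomorphically onto a component of $I\setminus I^1$. Compose it with the first return map to $I$. We obtain a diffeomorphism from a neighbourhood of $y$ in $I^j$ onto $I$, which we call a \emph{step}. The first $N$ returns of $0$ to $I$ occur at times $s,2s,\dots,Ns$ and miss $I^*$. Therefore $s(I^*)>Ns$, and a step takes time at most $s(I^*)+R(I)$.

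(1) Pulling back the domain of the step at $x_s\in I^{N-1}\setminus I^N$ by $f^s$ gives a child inside $I^*$. Next, the landing domain of $I'$ containing $x_{t(I)}$ avoids $\partial I$, so it lies in $I$. Its pull-back by $f^{t(I)}$ is a child of $I'$ inside $\Gamma I$.

(2) Apply the first construction to an entry domain $D\not\ni0$ which meets $\PC$. The transition time of the resulting child exceeds the entry time of $D$. Since $I^1$ is also a child, $R(I)\le t(I)$. If $D$ is a return domain, then the child determines $D$: it contains the last visit of $\mathcal O$ to $I$ before the transition time. This bounds the number of return domains. Finally, the intermediate pull-backs of $I$ along the orbit of $\Gamma I$ do not contain $0$. So they cannot contain $\Gamma I$, and by niceness they are disjoint from it. Thus $s(\Gamma I)\ge t(I)$.

(3) Suppose that a point of $\PC\cap I$ makes $p$ consecutive steps. Then it lies in intervals $I=D_0\supset D_1\supset\dots\supset D_p$ which are mapped diffeomorphically onto $I$ at times $0=n_0<n_1<\dots<n_p$. The numbers $e(D_i)+n_i$ increase strictly, so $p+1\le K$. Thus the point is in $I^*$ after at most $K-1$ steps. Returns from $I\setminus I^1$ are steps with $j=0$, so the same bound applies to them. Both inequalities follow.
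\end{proof}

The next lemma is where the positive measure of the basin enters.

\begin{lmm}[Bounded geometry at infinitely many scales]\label{lmm:window}
For every $G\ge1$ there are $\rho>0$ and arbitrarily small critical intervals $T$ with $|\Gamma^GT|\ge\rho|T|$.
\end{lmm}

\begin{proof}
Suppose instead that $|\Gamma^GT|/|T|\to0$ as $|T|\to0$. Take a small critical interval $Y$ and put $Y_n=\Gamma^nY$. In each block $Gi<n\le G(i+1)$ choose $n$ minimizing $|Y_n|/|Y_{n-1}|$, and denote this $Y_n$ by $T_i$. By Lemma~\ref{lmm:quoted}(3), $T_i$ is $\tau_i$-nice with $\tau_i\to\infty$. There is an iterate $\phi_i:T_i\to T_{i-1}$ which is a composition of at most $2G$ maps from a child to its parent. It sends $\partial T_i$ to $\partial T_{i-1}$, and it has at most $4^G$ laps and at most $2G$ critical values.

Call a return domain of $T_{i-1}$ exceptional if it contains $0$ or a critical value of $\phi_i$. Let $Z_i\subset T_i$ be the preimage of the exceptional domains. We define two families, each consisting of disjoint subintervals of $T_i$.
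\begin{itemize}
\item The \emph{down intervals} are the components of $\phi_i^{-1}(D)$, for non-exceptional return domains $D$. Each is mapped diffeomorphically onto $T_{i-1}$ by an iterate of $f$.
\item The \emph{up intervals} are the landing domains of $T_{i+1}$ which meet $Z_i$. Each is mapped diffeomorphically onto $T_{i+1}$.
\end{itemize}
Let $X$ be the basin. By minimality all orbits in $X$ accumulate at $0$, so the two families cover $X\cap T_i$.

The set $Z_i$ has at most $(2G+1)4^G$ components. By the Koebe principle and non-flatness, each is $\sigma_i$-well inside $T_i$, with $\sigma_i\to\infty$. An up interval either lies in $Z_i$ or contains an endpoint of a component of $Z_i$. In any case it lies in a return domain of $T_i$. Hence the up intervals are covered by a bounded number of intervals which are $\min(\sigma_i,\tau_i)$-well inside $T_i$.

A \emph{piece of level $i$} is an interval $P$ together with a diffeomorphism $f^n:P\to T_i$. Its \emph{successors} are the pull-backs to $P$ of the down and up intervals. They are pieces of levels $i-1$ and $i+1$. By the Koebe principle there is $i_0$ such that, for $i>i_0$, the successors of level $i+1$ have total length at most $|P|/16$. Give $P$ the weight $4^i|P|$. Then its successors have total weight at most $\frac14+\frac4{16}=\frac12$ times that of $P$.

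Start from $T_i$ and take successors repeatedly, stopping at level $i_0$. The total weight of the $k$-th generation tends to $0$. Therefore almost every point of $X\cap T_i$ lies in a piece of level $i_0$. Every $x\in X$ lands in every $T_i$, at a time which tends to infinity with $i$ unless $x$ is a preimage of $0$. So almost every $x\in X$ lies in pieces of level $i_0$ with arbitrarily large $n$. Their lengths tend to $0$, as there are no homtervals.

The set $\PC$ avoids $\partial T_{i_0}$, by minimality. Choose a closed interval $L\subset T_{i_0}$ containing $\PC\cap T_{i_0}$ in its interior, and a non-degenerate closed interval $U\subset L\setminus\PC$. Let $X'$ be the set of points of $X$ whose orbits avoid $U$. Since $X=\bigcup_nf^{-n}(X')$, it has positive measure. For almost every $x\in X'$, the pieces above satisfy $f^n(x)\in L$ once $n$ is large. By the Koebe principle, the pull-back of $U$ occupies a definite proportion of the pull-back of $L$, and it misses $X'$. This contradicts the Lebesgue density theorem.
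\end{proof}

\begin{lmm}[Comparison of return times]\label{lmm:tower}
There are $C,K$ and arbitrarily small critical intervals $B$ such that $\nu(B)\le K$ and $R(B^1)\le Cs(B)$.
\end{lmm}

\begin{proof}
Take $T$ from Lemma~\ref{lmm:window} with $G=5$. Put $B_0=(T^*)^*$ and $B_{j+1}=B_j^*$. By Lemma~\ref{lmm:quoted}(4), $|B_{j+1}|\le|B_j|/(1+2\tau_0)$. Let $p\ge1$ be the least index with $B_p\subset\Gamma B_0$. Lemma~\ref{lmm:times}(1) gives successively
$$B_0\supset\Gamma^2T,\qquad B_{p-1}\supset\Gamma B_0\supset\Gamma^3T,\qquad B_p\supset\Gamma^4T,\qquad \Gamma B_p\supset\Gamma^5T.$$
Hence $|\Gamma B_j|\ge\rho|T|$ for $j\le p$. This bounds $p$ independently of $T$. By Lemma~\ref{lmm:quoted}(5) it also gives $\nu(B_j)\le K$ for $j\le p$, with $K$ independent of $T$.

Let $B=B_p$ and $s=s(B)$. Since $B\subset\Gamma B_0$, we have $R(B_0)\le s(\Gamma B_0)\le s$. Also $s(B_j)\le s$ for $j\le p$. Lemma~\ref{lmm:times}(3) now gives $R(B_j)\le(2K)^js$ by induction, and then $R(B^1)\le K(2K)^ps$.
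\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ue}]
Let $B$ run through a sequence of intervals from Lemma~\ref{lmm:tower} shrinking to $0$, so that $s=s(B)\to\infty$. We may assume that $\frac1s\sum_{i<s}\delta_{x_i}$ converges to an invariant probability measure $\mu_*$. For $0\le i<s$, let $V_i$ be the entry domain of $B$ containing $x_i$. These intervals are disjoint, $V_0=B^1$, and $f^i(V_0)\subset V_i$. By the contraction principle, $\max_i|V_i|\to0$.

(1) Let $\mu$ be an invariant probability measure on $\PC$. The sets $f^{-j}(V_0)$, $1\le j\le Cs$, cover $\PC$. Hence $\mu(V_i)\ge\mu(V_0)\ge1/(Cs)$. For a continuous function $\varphi\ge0$ we get
$$\int\varphi\,d\mu\ge\frac1{Cs}\sum_{i<s}\inf_{V_i}\varphi\longrightarrow\frac1C\int\varphi\,d\mu_*.$$
So $\mu_*\le C\mu$. If $\mu$ is ergodic, this forces $\mu=\mu_*$, which proves uniqueness. For $x$ in the basin, every limit of the empirical measures of $x$ is invariant and supported on $\PC$, so it equals $\mu$.

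(2) By Lemma~\ref{lmm:times}(2),(3), the first return time to $V_0$ takes at most $K^K$ values on $\PC\cap V_0$. For one of these values $r\ge s$ we have $\mu(V_0\cap f^{-r}V_0)\ge\kappa/s$, where $\kappa=C^{-1}K^{-K}$. The same bound then holds for each $V_i\cap f^{-r}V_i$. Consequently
$$\mu\bigl\{x:|f^r(x)-x|\le\max_i|V_i|\bigr\}\ge\kappa .$$
If $\mu$ were mixing, the distribution of $(x,f^r(x))$ would converge to $\mu\times\mu$. Then $\mu\times\mu$ would give mass at least $\kappa$ to the diagonal, and $\mu$ would have an atom. This is impossible, because $\PC$ contains no periodic point.
\end{proof}

\section{Saddle-node cascades and irrational rotations}\label{sec:comb}

From now on $f(x)=|x|^\ell+c$, regarded as a map of $\mathbb R$. We use the cutting times $S_k$, the kneading map $Q$ and the closest precritical points $z_0>z_1>\dots>0$; see the Appendix. Put $z_{-1}=\infty$ and $d_k=|x_{S_k}|$. Let $g_k=\pm f^{S_k}$, with the sign chosen so that $g_k(0)=d_k$. The even function $g_k$ is a decreasing diffeomorphism on $(0,z_{k-1})$, and
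\begin{gather}
g_k(z_{k+1})=z_{Q(k+1)},\qquad g_k(z_k)=0,\qquad g_k(z_{k-1})=-d_{Q(k)}\quad(k\ge1),\label{eq:k1}\\
g_{k+1}=-g_{Q(k+1)}\circ g_k,\qquad z_{Q(k+1)}<d_k<z_{Q(k+1)-1}.\label{eq:k2}
\end{gather}
The restriction $k\geq1$ concerns only the last formula in \eqref{eq:k1}.

Any $g=\pm f^s$ can be written as $g(x)=H(|x|^\ell)$, where $H(v)=\pm f^{s-1}(v+c)$. The \emph{range} of $g$ is the image under $H$ of the maximal open interval around $0$ on which $H$ is a diffeomorphism. For $k\ge1$ the range of $g_k$ is $(-d_{Q(k)},e_k)$, where $e_0=\infty$ and, by \eqref{eq:k2},
\begin{equation}\label{eq:e}
e_{k+1}=-g_j\bigl(\min(e_k,z_{j-1})\bigr),\qquad j=Q(k+1).
\end{equation}

\begin{defn}[Cascade maps]
Let $a_n,b_n,\varepsilon_n$, $n\ge0$, be integers with $b_n\ge1$, $a_n\ge b_n+2$ and $\varepsilon_n\in\{0,2\}$. Put $r_0=0$, $m_0=1$ and
$$m_{n+1}=m_n+4a_n+\varepsilon_n,\qquad r_{n+1}=m_{n+1}-4b_n.$$
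Let $Q(0)=Q(1)=0$, and let $Q(m_n+1),\dots,Q(m_{n+1})$ be the initial segment of the periodic sequence with period
$$r_n,\ r_n,\ m_n,\ m_n+3.$$
A map with this kneading map is a \emph{cascade map}. The indices $m_n\le k<m_{n+1}$ form its \emph{$n$-th stage}.
\end{defn}

When $n$ is fixed we omit it, and a prime refers to $n+1$. Note that
\begin{equation}\label{eq:stage}
r'\ge m+8,\quad Q(r')=Q(m')\in\{r,m+3\},\quad r\le Q(k+1)\le m+3\ \text{ for }m\le k<m'.
\end{equation}

\begin{lmm}\label{lmm:exist}
Cascade maps exist for all $\ell>1$ and all such sequences. They are non-renormalizable, they belong to $\mathcal A$, and $\PC$ is a minimal Cantor set.
\end{lmm}

\begin{proof}
We check the conditions of Lemma~\ref{lmm:kneading}. Clearly $Q(k)<k$ for $k\geq 1$, and $Q(k)\to\infty$. Consider \eqref{eq:adm} for $m<k\le m'$. If $Q(k)=m+3$, then $Q^2(k)=m$ and $k\equiv m\pmod 4$. The two sequences agree until the left one reaches $Q(m'+1)=r'>m+3$. If $Q(k)\in\{r,m\}$ and $n\ge1$, then
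$$Q(Q^2(k)+1)\le Q^2(k)\le m_{n-1}+3<Q(k+1).$$
In the remaining cases, including $k=1$, we have $Q^2(k)=0$. The right sequence then begins with three zeros and the left one does not. Finally, $Q(k+1)=k\ge1$ holds only for $k=m_n+3$, and then $Q(k+2)<k$. So the map is not renormalizable.
\end{proof}

Each stage describes the passage of the critical orbit through a saddle-node cascade. The map being iterated, and its critical orbit, are
$$u=u_n=g_{m+2}\circ g_{m+3},\qquad w_j=u^j(0),\qquad W_n=w_1 .$$

\begin{lmm}[Structure of a stage]\label{lmm:stage}
\leavevmode
\begin{enumerate}
\item $W_n>0$, and $u$ is an increasing diffeomorphism of $(0,z_{m+3})$ onto $(W_n,d_{m+2})$ with $u(x)>x$.
\item For $m\le k\le m'-4$ we have $g_{k+4}=g_k\circ u$ and $u(z_{k+4})=z_k$. For $1\le j\le a$ we have $z_{m'-4j+1}<w_j<z_{m'-4j}$.
\item $e_k=d_{k-4}$ for $m+4\le k\le m'$, and $e_{m'+1}=e_{m'+2}=e_{m'+3}=d_{Q(r')}$. Moreover, $e_k\ge d_{m+3}$ for $m'\le k\le m'+3$.
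\item If $n\ge1$, the range of $u$ is $(-d_r,d_{m+2})$, and the range of $u^j$ contains $(w_{j-1},d_{m+2})$ for $1\le j\le a$.
\item If $n\ge1$, $m\le k<m'$ and $i<Q(k+1)$, then $g_i(d_k)\ge W_n$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) The first claims follow from \eqref{eq:k1} and $d_{m+3}<z_{m+2}$. If $u(x)\le x$, then $[0,x]$ is a homterval, which is impossible.

(2) By \eqref{eq:k2}, $g_{m+4}=-g_{m+3}\circ g_{m+3}=g_m\circ u$. By \eqref{eq:k1}, $u(z_{m+4})=g_{m+2}(z_{m+3})=z_m$. Both identities propagate in $k$ because $Q(k+5)=Q(k+1)$. For the second one, note that $u(z_{k+5})$ lies in $(0,z_k)$ and is mapped by $g_k$ to $z_{Q(k+1)}$. It follows that $w_j<u^j(z_{m'})=z_{m'-4j}$. Further,
$$g_{m+\varepsilon}(w_a)=d_{m'}<z_{r'-1}<g_{m+\varepsilon}(z_{m+\varepsilon+1}).$$
So $w_a>z_{m+\varepsilon+1}$, and pulling back by $u$ gives the other lower bounds.

(3) By \eqref{eq:e}, $e_1=e_2=e_3=\infty$, $e_4=d_0$ and $e_5=d_1$. So $e_{m+4}=d_m$ for $n=0$. Assume this for some $n$. Periodicity of $Q$ and \eqref{eq:e} give $e_k=d_{k-4}$ up to $k=m'$. Since $Q(m'-3)\in\{r,m\}$, we get $e_{m'}>z_m>d_{m+3}$. Also $d_{Q(r')}\ge d_{m+3}$, because $d_r>z_r$. As $d_{m+3}>z_{r'-1}$, the minimum in \eqref{eq:e} equals $z_{j-1}$ for $k=m',\dots,m'+3$ in turn. This gives the stated values and $e_{m'+4}=d_{m'}$.

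(4) By (3), the range of $g_{m+3}$ contains $(0,z_{m+1})$, which $g_{m+2}$ maps onto $(-d_r,d_{m+2})$. For $j<a$, the interval $(w_{j-1},z_{m+3})$ contains $w_j$, and $u$ maps it diffeomorphically onto $(w_j,d_{m+2})$. The claim follows by induction.

(5) Let $j=Q(k+1)$. If $i\le j-2$, then $d_k<z_{i+1}$ and $g_i(d_k)>z_{Q(i+1)}\ge z_i>W_n$. It remains to estimate $y=g_{j-1}(d_k)\in(0,z_{Q(j)})$. If $j=m+3$, then $k=m+3+4l$ with $l<a$, and $y=w_{l+1}\ge W_n$. Otherwise $Q(j)\le m_{n-1}+3$, and
$$g_{Q(j)}(y)=d_{k+1}<z_{r-1}<g_{Q(j)}(z_{Q(j)+1}).$$
Hence $y>z_{Q(j)+1}>W_n$.
\end{proof}

Now we choose the sequences according to the angle. The long cascades absorb the good rational approximations of $\theta$, while $b_n$ stays bounded. We write $\|\cdot\|$ for the distance to the nearest integer.

\begin{lmm}[Choice of combinatorics]\label{lmm:control}
For every irrational $\theta$ there are sequences $a_n,b_n,\varepsilon_n$ as above, with $b_n\le41$, and a constant $C$ such that $\|S_k\theta\|\le C2^{-n}$ for all $k$ in the $n$-th stage.
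\end{lmm}

\begin{proof}
Within a stage,
$$S_{m+1}=S_m+S_r,\quad S_{m+2}=S_m+2S_r,\quad S_{m+3}=2S_m+2S_r,\quad S_{k+4}=S_k+4S_r+3S_m.$$
We construct real numbers $\xi_n\equiv S_{r_n}\theta$ and $\eta_n\equiv S_{m_n}\theta$ modulo $1$. Put $\pi_n=4\xi_n+3\eta_n$, which is non-zero since $\theta$ is irrational. We require that $\kappa_n=(\eta_n-\xi_n)/\pi_n$ satisfies $|\kappa_n|\ge70$. To start, take $\xi_0=\theta-3L$ and $\eta_0=2\theta+4L$ with a large integer $L$.

Given $\xi$ and $\eta$, we have
$$7\eta=(1+4\kappa)\pi,\qquad 7(\eta+2\xi)=(3-2\kappa)\pi.$$
Take $\varepsilon=0$ if $\kappa<0$ and $\varepsilon=2$ otherwise. Then $\sigma=\eta+\varepsilon\xi$ satisfies $-7\sigma/\pi\ge137$. Let $N\ge137$ be an integer nearest to $-7\sigma/\pi$. Choose $b\in[35,41]$ such that $a=(N+4b)/7$ is an integer. Then $a-b=(N-3b)/7\ge2$. Put
$$\eta'=\sigma+a\pi,\qquad\xi'=\eta'-b\pi.$$
These numbers have the required residues, and $\pi'=7\sigma+N\pi$. Hence $|\pi'|\le|\pi|/2$ and $|\kappa'|=b|\pi/\pi'|\ge70$, which completes the induction.

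Since $7\eta'=\pi'+4b\pi$ and $7\xi'=\pi'-3b\pi$, the numbers $\xi_n,\eta_n$ are $O(2^{-n})$. So is $a_n\pi_n=\eta_{n+1}-\sigma_n$. The formulas for $S_k$ finish the proof.
\end{proof}

The passage from cutting times to a rotation factor uses the number system $\{S_k\}$, as in \cite{LM,BKP}. Here the series $\sum_k\|S_k\theta\|$ may diverge, but each stage contributes only a few digits.

\begin{lmm}[Semiconjugacy]\label{lmm:factor}
For a cascade map with the sequences of Lemma~\ref{lmm:control}, the assignment $x_N\mapsto N\theta$ extends to a semiconjugacy from $f|_{\PC}$ onto the rotation by $\theta$.
\end{lmm}

\begin{proof}
Expand $N\ge1$ greedily as $S_{k_1}+\dots+S_{k_p}$. Then $k_{l+1}<Q(k_l+1)\le k_l$. By \eqref{eq:stage}, at most four of the $k_l$ lie in any one stage. Therefore $\|N\theta\|\to0$ as $k_p\to\infty$.

We have $d_{k_l}<z_{k_{l+1}}$, and $g_k$ maps $[0,z_k]$ onto $[0,d_k]$. By induction, $|x_N|=g_{k_p}(y)$, where either $y=0$ or $0\le y\le d_{k_{p-1}}<z_{k_p}$. Since $d_k\to0$, there is a largest $d_k$ below $z_{k_p}$. So $|x_N|$ has a positive lower bound depending only on $k_p$. We conclude that for each $\delta>0$ there is an open neighbourhood $U$ of $0$ such that $x_N\in U$ implies $\|N\theta\|<\delta$.

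Given $x\in\PC$, choose $j$ with $f^j(x)\in U$. All $x_N$ near $x$ satisfy $\|(N+j)\theta\|<\delta$. Thus the assignment extends continuously to $\PC$. The extension intertwines $f$ with the rotation, and its image is closed and dense.
\end{proof}

\section{A priori bounds}\label{sec:bounds}

Let $f$ be a cascade map. We measure distances between positive numbers by
$$\dist xy=\ell\,|\log(x/y)|,$$
with $\dist x0=\infty$. For $g=\pm f^s$, written as $g(x)=H(|x|^\ell)$, put
$$\Lambda g(x)=\left|\frac{xg'(x)}{g(x)}\right|,\qquad E(g)=\ell\left|\frac{H'(0)}{H(0)}\right|.$$
Thus $\Lambda g$ is the derivative of $|g|$ in this metric. It satisfies the chain rule, and $E(\tilde g\circ g)=E(g)\,\Lambda\tilde g(g(0))$.

Suppose that $g$ is a diffeomorphism on $(0,x]$ and that $d=g(0)$ and $y=g(x)$ are positive. Let $e$ be a point in the closure of the range of $g$ such that $d$ lies between $e$ and $y$. Lemma~\ref{lmm:schwarz}(1) gives
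\begin{equation}\label{eq:lambda}
\Lambda g(x)\le\frac{\ell|y-d|}{y}\left(1+\frac{|y-d|}{|d-e|}\right).
\end{equation}

\begin{lmm}[Lower bounds]\label{lmm:lower}
Let $\ell>1$. For all large $n$ and $m_n\le k\le m_n+3$, the ratios $e_k/d_k$ and $d_k/z_{k+1}$ are at least $1+\frac1{4\ell}$.
\end{lmm}

\begin{proof}
Write these ratios as $1+\gamma_k/\ell$ and $1+\delta_k/\ell$. By \eqref{eq:k1}, $g_k$ has a fixed point in $(z_{k+1},z_k)$. It is repelling, so \eqref{eq:lambda} gives $1\le\delta_k(1+\delta_k/\gamma_k)$. Hence
$$\delta_k\ge\min\bigl(1/2,\sqrt{\gamma_k/2}\bigr).$$
For $m'\le k\le m'+3$ we have $e_k\ge d_{m+3}$ and $d_k<z_{r'-1}<z_{m+4}$, so $\gamma_k\ge\delta_{m+3}$. Iterating with $k=m'+3$ gives $\liminf\delta_{m_n+3}\ge1/2$. Both bounds follow.
\end{proof}

\begin{thm}[Uniform bounds]\label{thm:bounds}
For every $B$ there are $C_0$ and $\ell_1$ such that the following holds. If $f$ is a cascade map with $\sup b_n\le B$ and $\ell\ge\ell_1$, then for all large $k$
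\begin{equation}\label{eq:bounds}
\dist{z_{k+1}}{z_{Q(k+1)}}\le C_0,\qquad \dist{z_{Q(k+1)}}{d_k}\ge1/C_0 .
\end{equation}
\end{thm}

\begin{proof}
Put $L_p=\dist{W_p}{W_{p+1}}$. Fix a large $n$ and let
$$\Omega=[e^{-1/\ell}W_{n+1},\,W_{n-4}],\qquad M=2+L_{n-4}+\dots+L_n.$$
By Lemma~\ref{lmm:stage}(2), $\Omega$ contains all $z_k$ with $m_{n-3}\le k\le m_{n+1}+4$. So it contains the points $d_k$ and $w_1,\dots,w_a$ of the stages $n-2,\dots,n+1$.

Call a quantity \emph{tame} if it is at most $CM^Ce^{CM/\ell}$, where $C$ depends only on $B$. For $x,y\in\Omega$, both $x/y$ and $\ell|x-y|/y$ are tame. Since $|d-e|\ge d\min(1,\dist de)/(2\ell)$, the right side of \eqref{eq:lambda} is tame whenever $d,y\in\Omega$ and $1/\dist de$ is tame. Our aim is to prove that $e^{L_n}$ is tame.

\smallskip
\textbf{Step 1: the beginning of a stage.} Consider one of the stages $n-2,\dots,n+1$ and omit its index. Lemma~\ref{lmm:lower} shows that for $m\le k\le m+3$,
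\begin{equation}\label{eq:same}
\Lambda g_k(x)\text{ is tame whenever }0<x<z_k\text{ and }g_k(x)\in\Omega.
\end{equation}
By the chain rule, $\Lambda u$ is tame on $(0,z_{m+4}]$. Also, $g_{m+3}$ maps a part of $[z_{m+4},z_{m+3}]$ onto the interval $[e^{-1/\ell}z_{m+3},z_{m+3}]\subset\Omega$, which has length $1$ in our metric. So $1/\dist{z_{m+4}}{z_{m+3}}$ is tame.

\smallskip
\textbf{Step 2: the end of a stage.} By Lemma~\ref{lmm:stage}(2), $[w_{a-1},w_a]\supset[z_{m+4},z_{m+3}]$. Pull this interval back by $u$ at most $B+1$ times. By Step 1, $1/\dist{w_{j-1}}{w_j}$ is tame for $a-b-1\le j\le a$. For such $j$, apply \eqref{eq:lambda} to $u^j$ with $d=w_j$ and $e=w_{j-1}$, as Lemma~\ref{lmm:stage}(4) allows. We find that $\Lambda(u^j)$ is tame on $(0,z_{m+4j}]$, however large $a$ is.

If $r'-1\le k\le m'$, then $g_k=g_{m+i}\circ u^j$ with $0\le i\le3$ and $j$ in this range, and $u^j(z_k)=z_{m+i}$. Hence \eqref{eq:same} holds for $k$. Altogether, \eqref{eq:same} holds for
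$$r_p-1\le k\le m_p+3,\qquad p\in\{n-1,n,n+1\}.$$

\smallskip
\textbf{Step 3: from $d_k$ to $d_{k+1}$.} Let $k$ be in stage $n$ or $n+1$, and let $j=Q(k+1)$. We claim that
\begin{equation}\label{eq:opp}
\Lambda g_j(x)\text{ is tame whenever }z_j<x\le d_k\text{ and }|g_j(x)|\in\Omega.
\end{equation}
Write $g_j=-g_{Q(j)}\circ g_{j-1}$. By \eqref{eq:stage}, both $j-1$ and $Q(j)$ are among the indices of Step 2. By Lemma~\ref{lmm:stage}(5), $W_{n+1}\le g_{j-1}(x)<z_{Q(j)}$, so $g_{j-1}(x)\in\Omega$. Now apply \eqref{eq:same} twice.

\smallskip
\textbf{Step 4: comparison of two stages.} In this step unprimed letters refer to stage $n$. Apply Lemma~\ref{lmm:schwarz}(2) to $u^{a-2}$, with $v=W_n^\ell$ and $e=d_{m+2}$. It gives
$$E(u^{a-2})\,W_n^\ell\le\frac{\ell(w_{a-1}-w_{a-2})}{w_{a-2}}\cdot\frac{d_{m+2}-w_{a-2}}{d_{m+2}-w_{a-1}}.$$
The right side is tame, because $d_{m+2}-w_{a-1}\ge d_{m+2}-z_{m+3}\ge z_{m+3}/(4\ell)$. Since $g_{m'}=g_{m+\varepsilon}\circ u^a$,
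\begin{multline*}
\frac{E(u_{n+1})}{E(u^{a-2})}=\Lambda u(w_{a-2})\,\Lambda u(w_{a-1})\,\Lambda g_{m+\varepsilon}(w_a)\\
\times\Lambda g_{m'+2}(d_{m'+3})\prod_{k=m'}^{m'+2}\Lambda g_{Q(k+1)}(d_k).
\end{multline*}
All seven factors are tame by Steps 1 and 3. So $E(u_{n+1})W_n^\ell$ is tame.

For a lower bound, put $W=W_{n+1}$ and $x=\min\bigl((1+\frac1{4\ell})W,\ z_{m'+3}\bigr)$. Then $y=u_{n+1}(x)$ is at least $(1+\frac1{4\ell})W$. This follows from $u_{n+1}(x)>x$ in the first case, and from Lemma~\ref{lmm:lower} with $k=m'+2$ in the second. Lemma~\ref{lmm:schwarz}(1) with $e=0$ gives
$$E(u_{n+1})\ge\frac{\ell(1-W/y)}{x^\ell}\ge\frac1{7W^\ell}.$$
Therefore $e^{L_n}=(W_n/W_{n+1})^\ell$ is tame.

\smallskip
\textbf{Step 5: conclusion.} We have proved that $L_n\le \log C+C\log M+CM/\ell$. For $\ell\ge\ell_1=20C$ this gives $L_n\le C_1+M/10$, and hence
$$L_n\le C_2+\tfrac49\max(L_{n-4},\dots,L_{n-1}),$$
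where $C_1,C_2$ depend only on $B$. Thus $\limsup L_n\le2C_2$. For large $n$, the tame quantities above are therefore bounded in terms of $B$ alone.

Let $k$ be in stage $n$ and $j=Q(k+1)$. Both $z_{k+1}$ and $z_j$ lie in $\Omega$, which gives the first bound in \eqref{eq:bounds}. The map $|g_j|$ sends a part of $(z_j,d_k]$ onto $[e^{-1/\ell}d_{k+1},d_{k+1}]\subset\Omega$. So \eqref{eq:opp} gives the second.
\end{proof}

\section{Drift and the basin of attraction}\label{sec:drift}

The bounds \eqref{eq:bounds} are all that the random walk argument needs.

\begin{lmm}[Criterion for attraction]\label{lmm:drift}
For every $C_0$ there is $\ell_2$ such that the following holds. If $\ell\ge\ell_2$, $Q(k)\to\infty$, and \eqref{eq:bounds} holds for all large $k$, then the basin of $\PC$ has positive measure.
\end{lmm}

\begin{proof}
Let \eqref{eq:bounds} hold for $k\ge k_*$. Define $F=g_k$ on $U_k=(z_{k+1},z_k)$. Then $F(U_k)=(0,z_{Q(k+1)})$, so $F$ is a Markov map. Pick $x$ uniformly in $U_{k_0}$, where $k_0$ will be chosen large. Define $k_t$ by $F^t(x)\in U_{k_t}$, and put $Y_t=-\ell\log z_{k_t+1}$.

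Condition on $k_0,\dots,k_t$, with $k=k_t\ge k_*$, and write $z=z_{Q(k+1)}$, $d=d_k$. The corresponding cylinder is mapped by $F^{t+1}$ onto $(0,z)$. This branch extends to a diffeomorphism onto $(0,d)$, because the branch of $F^t$ covers $(0,z_k)$. Let $p$ be the conditional density of $F^{t+1}(x)$. By \eqref{eq:concave}, $p(y)(d-y)^2$ is non-increasing. Comparing $p$ with the density proportional to $(d-y)^{-2}$ on $(0,z)$, we obtain
$$\mathbb P\bigl(F^{t+1}(x)\le y\bigr)\ge\frac yz\cdot\frac{d-z}{d-y},\qquad 0<y\le z.$$
Take $y=ze^{-s/\ell}$ with $0\le s\le\ell$. Then $z-y\le zs/\ell$, while $d-z\ge z/(C_0\ell)$. Moreover, $-\ell\log z\ge Y_t-C_0$ and $Y_{t+1}\ge-\ell\log F^{t+1}(x)$. Hence $Y_{t+1}-Y_t\ge-C_0$, and
$$\mathbb P\bigl(Y_{t+1}-Y_t\ge s-C_0\bigr)\ge\frac1{3(1+C_0s)}.$$
So $Z_t=\min(Y_{t+1}-Y_t,\ \ell-C_0)$ takes values in an interval of length $\ell$, and its conditional mean is at least
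$$-C_0+\frac{\log(1+C_0\ell)}{3C_0}.$$
Choose $\ell_2$ so that this is at least $2$ for $\ell\geq\ell_2$.

From the first time when $k_t<k_*$ on, redefine $Z_t=2$. By the Azuma--Hoeffding inequality, for $A>0$,
$$\mathbb P\bigl(Z_0+\dots+Z_{t-1}<t-A\text{ for some }t\ge1\bigr)\le\sum_{t\ge1}e^{-2(t+A)^2/(t\ell^2)}.$$
Fix $A$ so that this sum is less than $1$, and then $k_0$ so that $Y_0\ge A-\ell\log z_{k_*+1}$. On the complementary event, induction gives $Y_t\ge Y_0-A+t$ and $k_t\ge k_*$ for all $t$. Thus $k_t\to\infty$ on a set of positive measure.

For such $x$, the part of the $f$-orbit corresponding to the $t$-th application of $F$ runs through the intervals $f^i([0,z_{k_t}])\ni x_i$, $1\le i\le S_{k_t}$. The last of them has length $d_{k_t}\to0$. By the contraction principle their lengths tend to $0$ uniformly. Hence $\omega(x)\subset\PC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rot}]
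Take $C_0,\ell_1$ from Theorem~\ref{thm:bounds} with $B=41$, then $\ell_2$ from Lemma~\ref{lmm:drift}, and put $\ell_0=\max(\ell_1,\ell_2)$. Given $\theta$ and $\ell\ge\ell_0$, let $f$ be a cascade map with the sequences of Lemma~\ref{lmm:control}. By Lemmas~\ref{lmm:exist} and~\ref{lmm:drift} it is non-renormalizable and has a wild attractor. Lemma~\ref{lmm:factor} provides the semiconjugacy.
\end{proof}

\section{Cascades entered in the middle}\label{sec:middle}

After passing through the $n$-th cascade, the critical orbit enters it again, about $b_n$ steps from its beginning and $a_n-b_n$ steps from its end. We now let both numbers grow. Let $f$ be a cascade map of any order $\ell>1$ with
$$b_n=n+2,\qquad a_n=2n+4,\qquad\varepsilon_n=0.$$
Theorem~\ref{thm:children} follows from the next two lemmas.

\begin{lmm}
The number of children of a nice interval $T=(-t,t)$ is bounded independently of $T$ and $\ell$.
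\end{lmm}

\begin{proof}
Let $n\geq0$ be the least index with $z_{m_{n+1}}\le t$. A transition time $s$ satisfies $|x_s|<t$, and the range of $f^s$ contains $T$. Let $S_k\le s<S_{k+1}$, with $k$ in stage $p$. Discarding finitely many $s$, assume $p\ge5$. By \eqref{eq:stage} and Lemma~\ref{lmm:stage}(3),
$$z_{m_p+3}<d_k<z_{m_{p-1}},\qquad e_k<z_{m_{p-3}}.$$

If $s=S_k$, then $d_k<t\le e_k$, so $|p-n|\le3$. For $k$ in one stage and one residue class modulo $4$, the intervals $(d_k,e_k]$ are disjoint by Lemma~\ref{lmm:stage}(3). This leaves a bounded number of values of $s$.

Let $s>S_k$ and $j=Q(k+1)$. Since the range of $f^s$ contains $0$, we must have $s=S_k+S_i$ with $i<j$ and $z_i<e_k$. In particular $e_k>z_{j-1}$, which forces $k\le m_p+3$; also $m_{p-3}<i<m_p+3$. Further, $g_i(d_k)<t\le d_i$. By Lemma~\ref{lmm:stage}(5) this gives $W_p<t<z_{m_{p-4}}$, so $|p-n|\le4$. Thus there are boundedly many $k$, and it remains to bound the number of $i$ for each of them.

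We have $t=g_i(x)$ for some $x\in[0,d_k)$. Let $i=m_q+h+4l$ lie in stage $q$, where $0\le h\le3$, and suppose that $i+8\le\min(j-1,m_{q+1})$. Then $x<z_{i+8}$, so $t>z_{Q(i+1)}\ge z_{m_q+3}$. The forward orbit of $t=g_{m_q+h}(u_q^l(x))$ contains one of the points $\pm u_q^{l+1}(x)$. But
$$0<u_q^{l+1}(x)<z_{m_q+h+4}<t,$$
contrary to the niceness of $T$. Hence $i$ is within $8$ of $j$ or of $m_{q+1}$, where $p-3\le q\le p$.
\end{proof}

\begin{lmm}
The map $f$ has no wild attractor.
\end{lmm}

\begin{proof}
Suppose that it has one. Let $T=(-t,t)$ be a critical interval with $z_{m'+3}<t\le z_{m+3}$. If $t\le d_{m'+2}$, then $T$ contains $W_{n+1}$ and lies in the range $(-d_{r'},d_{m'+2})$ of $u_{n+1}$. So it has a child inside $(-z_{m'+3},z_{m'+3})$. If $t>d_{m'+2}$, then $T$ lies in the range $(-d_{r'},e_{m'+2})$ of $g_{m'+2}$. So it has a child of half-length at most $z_{m'+1}<d_{m'+2}$. In both cases $\Gamma^2T\subset(-z_{m'+3},z_{m'+3})$.

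Lemma~\ref{lmm:window} with $G=4$ now gives $\rho>0$ and infinitely many stages with $z_{m'+3}\ge\rho z_{m+3}$. Consider such a stage. Apply Lemma~\ref{lmm:schwarz} to $g_{m'}$ twice: part (1) with $v=z_{m'}^\ell$, $e=e_{m'}$, and part (2) with $v=z_{m'+1}^\ell$, $e=0$. Comparing the two bounds for $|H'(0)|$ and using Lemma~\ref{lmm:lower}, we get
$$\frac{d_{m'}-z_{r'}}{z_{r'}}\ge\left(\frac{z_{m'+1}}{z_{m'}}\right)^{\ell}\frac{e_{m'}-d_{m'}}{e_{m'}}\ge\frac{\rho^\ell}{4\ell+1}.$$
Let $D(x)=u(x)-x$. We have $u(z_{r'})=z_{r'-4}>d_{m'}$ and $u(z_{m+3})=d_{m+2}$. So $D(z_{r'})$ and $D(z_{m+3})$ are at least $\delta z_{m+3}$, with $\delta>0$ independent of the stage.

Since $u$ has negative Schwarzian derivative, the set $\{u'>1\}\subset(0,z_{m+3})$ is an interval, possibly empty. Thus $D$ first decreases, then increases, then decreases. It follows that $D\ge\delta z_{m+3}$ on all of $[0,z_{r'}]$ or on all of $[z_{r'},z_{m+3}]$. The $u$-orbit of $z_{m'}$ makes $b$ steps in the first of these intervals and $a-b-1$ steps in the second. Hence $\min(b,a-b-1)\le1/\delta$, which is false for large $n$.
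\end{proof}

\section{Appendix}

\subsection{Real bounds}

A map in $\mathcal A$ has no \emph{homtervals}, that is, no intervals on which all iterates are monotone. It also satisfies the \emph{contraction principle}: for every $\epsilon>0$ there is $\delta>0$ such that $|f^n(J)|<\delta$ implies $|J|<\epsilon$, for all intervals $J$ and all $n\ge0$. See \cite{BL,dMvS}.

The statements below are taken from \cite{LS}, with the numbering of the arXiv version. Part (1) is due to Blokh and Lyubich \cite{BL}, and part (4) to Martens \cite{M} and Kozlovski \cite{Ko}.

\begin{lmm}\label{lmm:quoted}
Let $f\in\mathcal A$ have a wild attractor. There are $\tau_0>0$ and $\lambda\in(0,1)$ such that the following holds for every small symmetric nice interval $I$.
\begin{enumerate}
\item \textup{(Proposition 2.1.)} The set $\omega(0)$ is minimal and contains $0$, and $I$ has finitely many children.
\item \textup{(Koebe principle, Theorem 3.1.)} Let $f^n:P\to I$ be a diffeomorphism, and let $J\subset P$ be an interval whose image is $\tau$-well inside $I$. Then $J$ is $\frac{0.9\tau^2}{1+2\tau}$-well inside $P$, and the distortion of $f^n|_J$ is bounded in terms of $\tau$.
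\item \textup{(Lemma 3.5.)} A child which is $\tau$-well inside $I$ is $\tau'$-nice, where $\tau'>0$ depends only on $\tau$ and tends to infinity with $\tau$.
\item \textup{(Theorem 3.2 with Lemma 3.5.)} The interval $(I^*)^1$ is $\tau_0$-well inside $I^*$.
\item \textup{(Proposition 3.7.)} If $I^1$ is $\tau_0$-well inside $I$, then the children $J_1\supsetneq J_2\supsetneq\cdots$ of $I^*$ satisfy $|J_k|\le\lambda^{k-1}|I^*|$.
\end{enumerate}
\end{lmm}

\subsection{Kneading maps}

Let $f(x)=|x|^\ell+c$ with $c<0$, and put $z_{-1}=\infty$. Inductively, the \emph{cutting time} $S_k$ is the least positive integer such that $f^{S_k}$ has a zero in $(0,z_{k-1})$, and $z_k$ is this zero. Thus $S_0=1$. The difference of two consecutive cutting times is a cutting time, and the \emph{kneading map} is defined by $S_k=S_{k-1}+S_{Q(k)}$ and $Q(0)=0$. Relations \eqref{eq:k1} and \eqref{eq:k2} and the next lemma are standard; see \cite{HK}, \cite[\S2]{B1} and \cite[\S2]{CR}.

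\begin{lmm}\label{lmm:kneading}
Suppose that $Q(0)=0$, $Q(k)\to\infty$, and that for every $k\ge1$ we have $Q(k)<k$ and
\begin{equation}\label{eq:adm}
\bigl(Q(k+j)\bigr)_{j\ge1}\succeq\bigl(Q(Q^2(k)+j)\bigr)_{j\ge1}
\end{equation}
in the lexicographic order. Then for every $\ell>1$ some map $|x|^\ell+c$ has kneading map $Q$. For such a map $\omega(0)=\PC$ is a minimal Cantor set. The map is renormalizable if and only if there is $k\ge1$ with $Q(k+j)\ge k$ for all $j\ge1$.
\end{lmm}

By Singer's theorem all periodic points of such a map are repelling. So its restriction to its maximal invariant compact interval belongs to $\mathcal A$. In particular $z_k\to0$ and $d_k\to0$.

\subsection{One-sided Koebe estimates}

Let $H$ be a diffeomorphism of an open interval with non-positive Schwarzian derivative. Then $\phi=|(H^{-1})'|^{-1/2}$ is positive and concave on the image. So for every point $e$ in the closure of the image,
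\begin{equation}\label{eq:concave}
\phi(t)/|t-e|\ \text{ does not increase as $t$ moves away from $e$.}
\end{equation}

\begin{lmm}\label{lmm:schwarz}
Let $0$ and $v>0$ belong to the domain of $H$, and put $d=H(0)$, $y=H(v)$.
\begin{enumerate}
\item If $d$ lies strictly between $e$ and $y$, then
$$|H'(v)|\le\frac{|y-d|}{v}\cdot\frac{|y-e|}{|d-e|},\qquad |H'(0)|\ge\frac{|y-d|}{v}\cdot\frac{|d-e|}{|y-e|}.$$
\item If $y$ lies strictly between $d$ and $e$, then
$$|H'(0)|\le\frac{|y-d|}{v}\cdot\frac{|d-e|}{|y-e|}.$$
\end{enumerate}
By continuity, the lower bound in (1) also holds when $v$ is an endpoint of the domain.
\end{lmm}

\begin{proof}
We have $v=\bigl|\int_d^y\phi^{-2}\bigr|$, $\phi(d)^2=|H'(0)|$ and $\phi(y)^2=|H'(v)|$. Use \eqref{eq:concave} to compare $\phi(t)/|t-e|$ with its values at $d$ and at $y$. The three inequalities then follow from
$$\left|\int_d^y\frac{dt}{(t-e)^2}\right|=\frac{|y-d|}{|d-e|\,|y-e|}.$$
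\end{proof}

\begin{thebibliography}{BKNS}

\bibitem[AC]{AC} Lori Alvin and Jernej \v{C}in\v{c}, \emph{Recurrence, symbolic dynamics, and wild attractors for unimodal maps}. arXiv:2606.02308 (2026).

\bibitem[BL]{BL} Alexander Blokh and Mikhail Lyubich, \emph{Measurable dynamics of $S$-unimodal maps of the interval}. Ann. Sci. \'Ecole Norm. Sup., Vol. 24 (1991), pp. 545--573.

\bibitem[BB]{BB} Konstantin Bogdanov and Alexander Bufetov, \emph{Irrational rotation dynamics for unimodal maps}. arXiv:2211.07252 (2022).

\bibitem[Bo]{Bo} Michael Boshernitzan, \emph{A condition for unique ergodicity of minimal symbolic flows}. Ergodic Theory Dynam. Systems, Vol. 12 (1992), pp. 425--428.

\bibitem[B1]{B1} Henk Bruin, \emph{Topological conditions for the existence of absorbing Cantor sets}. Trans. Amer. Math. Soc., Vol. 350 (1998), pp. 2229--2263.

\bibitem[B2]{B2} Henk Bruin, \emph{Minimal Cantor systems and unimodal maps}. J. Difference Equ. Appl., Vol. 9 (2003), pp. 305--318.

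\bibitem[BKNS]{BKNS} Henk Bruin, Gerhard Keller, Tomasz Nowicki and Sebastian van Strien, \emph{Wild Cantor attractors exist}. Ann. of Math., Vol. 143 (1996), pp. 97--130.

\bibitem[BKP]{BKP} Henk Bruin, Gerhard Keller and Matthias St.~Pierre, \emph{Adding machines and wild attractors}. Ergodic Theory Dynam. Systems, Vol. 17 (1997), pp. 1267--1287.

\bibitem[CR]{CR} Mar\'ia Isabel Cortez and Juan Rivera-Letelier, \emph{Invariant measures of minimal post-critical sets of logistic maps}. Israel J. Math., Vol. 176 (2010), pp. 157--193.

\bibitem[DG]{DG} Artem Dudko and Denis Gaidashev, \emph{Wild attractors for Fibonacci maps}. arXiv:2406.19019 (2024).

\bibitem[HK]{HK} Franz Hofbauer and Gerhard Keller, \emph{Quadratic maps without asymptotic measure}. Comm. Math. Phys., Vol. 127 (1990), pp. 319--337.

\bibitem[K]{K} Anatole Katok, \emph{Interval exchange transformations and some special flows are not mixing}. Israel J. Math., Vol. 35 (1980), pp. 301--310.

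\bibitem[Ko]{Ko} Oleg Kozlovski, \emph{Getting rid of the negative Schwarzian derivative condition}. Ann. of Math., Vol. 152 (2000), pp. 743--762.

\bibitem[LS]{LS} Simin Li and Weixiao Shen, \emph{The topological complexity of Cantor attractors for unimodal interval maps}. Trans. Amer. Math. Soc., Vol. 368 (2016), pp. 659--688; arXiv:1207.2872.

\bibitem[L]{L} Mikhail Lyubich, \emph{Combinatorics, geometry and attractors of quasi-quadratic maps}. Ann. of Math., Vol. 140 (1994), pp. 347--404.

\bibitem[LM]{LM} Mikhail Lyubich and John Milnor, \emph{The Fibonacci unimodal map}. J. Amer. Math. Soc., Vol. 6 (1993), pp. 425--457.

\bibitem[M]{M} Marco Martens, \emph{Distortion results and invariant Cantor sets of unimodal maps}. Ergodic Theory Dynam. Systems, Vol. 14 (1994), pp. 331--349.

\bibitem[MW]{MW} Marco Martens and Bj\"orn Winckler, \emph{Physical measures for infinitely renormalizable Lorenz maps}. arXiv:1412.8041 (2014).

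\bibitem[dMvS]{dMvS} Welington de Melo and Sebastian van Strien, \emph{One-Dimensional Dynamics}. Springer (1993).

\bibitem[Sh]{Sh} Weixiao Shen, \emph{Decay of geometry for unimodal maps: an elementary proof}. Ann. of Math., Vol. 163 (2006), pp. 383--404.

\end{thebibliography}
\end{document}
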